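\documentclass[letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\arr}{\mathcal{H}}
\newcommand{\from}{\colon\thinspace}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}

\title{Injective models for symmetric spaces and Euclidean buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which symmetric spaces of noncompact type and thick Euclidean buildings are quasiisometric to injective metric spaces. They are exactly those with no factor of type $E_6$, $E_7$, $E_8$, $F_4$, or $G_2$. In particular, the symmetric space of $\SL_n(\R)$ is quasiisometric to an injective space for every $n$, although for $n=3$ and $n\geq5$ the group has no proper cobounded action on one.

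The negative half follows from a general obstruction. If a quasiflat of top rank in an injective space branches along coarsely dense families of parallel hyperplanes, then in suitable linear coordinates their directions are mirrors of the hyperoctahedral group. As another application, we give a $2$--dimensional CAT(0) free-by-cyclic group that is not quasiisometric to any injective space.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Injective metric spaces carry a form of nonpositive curvature modeled on the $\ell^\infty$ norm. A geodesic space is \emph{injective} if any collection of closed balls that meet pairwise has a common point. Say that a space \emph{has an injective model} if it is quasiisometric to an injective space. Hyperbolic groups have injective models \cite{Lan13}, as do Helly groups \cite{CCGHO} and hierarchically hyperbolic spaces \cite{HHP23}. Cashen, Chu, and Tao \cite{CCT} recently added all finitely generated Coxeter groups to this list. It is natural to ask whether every CAT(0) group has an injective model and, as a first case, which symmetric spaces and Euclidean buildings do. This paper answers both questions.

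The known negative results in this setting concern group actions. Hoda \cite{Hod23} showed that a crystallographic group acts properly and coboundedly on an injective space exactly when its point group is conjugate into the hyperoctahedral group of signed permutation matrices. Haettel \cite{Hae22} showed that $\SL_n(\R)$ and $\SL_n(\mathbb{Q}_p)$ have no such action when $n=3$ or $n\geq5$, and asked for which uniform lattices there is one \cite{Hae23}. These obstructions do not rule out an injective model; indeed, every crystallographic group has one. Filling inequalities and combings do not help either, because symmetric spaces and Euclidean buildings are Lipschitz retracts of injective spaces \cite{LS05}.

On the positive side, Haettel \cite{Hae22,Hae24}, extending \cite{CCHO,Hir20}, constructed equivariant injective models for buildings of types $\widetilde B_n$, $\widetilde C_n$, and $\widetilde D_n$, and for the classical symmetric spaces not of type $\SL$. In type $A_n$ his models require an extra $\R$ factor. To our knowledge, existence of an injective model was undecided already for $\SL_3(\R)/\SO(3)$ and for $\widetilde A_2$ buildings, and no CAT(0) group was known to lack one.

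By a \emph{standard space} we mean a finite product whose factors are lines, irreducible symmetric spaces of noncompact type, or thick irreducible simplicial Euclidean buildings. Buildings need not be locally finite or come from algebraic groups. The \emph{type} of a factor is that of its spherical Weyl group, so for a symmetric space it is read from the restricted root system. The \emph{Weyl arrangement} of a standard space of rank $n$ is the set of reflection hyperplanes of its Weyl group in $\R^n$. We call a set of linear hyperplanes \emph{hyperoctahedral} if there are linear coordinates in which each of them has the form $\{x_i=0\}$ or $\{x_i=\pm x_j\}$.

\begin{theorem}\label{thm:classification}
Let $X$ be a standard space of rank $n$. The following are equivalent:
\begin{enumerate}
\item $X$ is quasiisometric to an injective metric space.\label{item:model}
\item $X$ quasiisometrically embeds in an injective metric space of asymptotic rank at most $n$.\label{item:embed}
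\item The Weyl arrangement of $X$ is hyperoctahedral.\label{item:arrangement}
\item $X$ has no factor of type $E_6$, $E_7$, $E_8$, $F_4$, or $G_2$.\label{item:type}
\end{enumerate}
\end{theorem}

The coordinates in \eqref{item:arrangement} need not be permuted by the Weyl group. This is why type $A_n$ falls on the positive side, in contrast with the results of Hoda and Haettel. For comparison, Haettel \cite{Hae16} showed that a symmetric space or thick Euclidean building has a coarse median only when all of its factors have rank one.

\begin{corollary}\label{cor:lattices}
A uniform lattice in a semisimple algebraic group over a local field is quasiisometric to an injective space if and only if the relative root system has no component of exceptional type.
\end{corollary}

J{\o}rgensen and Lang introduced a higher rank version of Gromov's four point condition, called $(n,*)$--hyperbolicity. A space satisfies it if and only if its injective hull has asymptotic rank at most $n$ \cite[Theorem~1.4]{JL}. They note that symmetric spaces of rank $n\geq2$ fail it for the Riemannian metric, while Haettel's Finsler metrics satisfy it. Theorem~\ref{thm:classification} determines when a change of metric can succeed:

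\begin{corollary}\label{cor:JL}
A standard space of rank $n$ is quasiisometric to an $(n,*)$--hyperbolic space if and only if it has no factor of exceptional type.
\end{corollary}

\medskip

The negative half of Theorem~\ref{thm:classification} comes from an obstruction that applies to arbitrary metric spaces. Roughly, a quasiflat \emph{branches along} a linear hyperplane $H$ if a half-flat leaves it near every translate of $H$; see Definition~\ref{def:branching}.

\begin{theorem}\label{thm:obstruction}
Let $X$ be a metric space that quasiisometrically embeds in an injective space of asymptotic rank at most $n$. For every quasiisometric embedding $\phi\from\R^n\to X$, the set of linear hyperplanes along which $\phi$ branches is hyperoctahedral. In particular, it has at most $n^2$ elements.
\end{theorem}

The bound is attained by thick $\widetilde C_n$ buildings. Our notion of branching is adapted from the richly branching flats of Munro and Petyt \cite{MP}, who show that $n+1$ branching directions obstruct a coarse median of rank $n$; see also \cite{BBP}. When both source and target are symmetric spaces or buildings of equal rank, Fisher and Whyte \cite{FW18} showed that a quasiisometric embedding induces a linear embedding of Weyl arrangements. Theorem~\ref{thm:obstruction} says that in this respect every injective space behaves like a target of type $B_n$.

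In rank two the obstruction detects the cross ratio of four lines, which gives small examples:

\begin{corollary}\label{cor:free_by_cyclic}
The $2$--dimensional CAT(0) free-by-cyclic group
\[\Gamma=\langle a,t,s_0,s_1,s_2,s_3\mid [a,t]=1,\ [s_i,a^it]=1\text{ for }0\leq i\leq3\rangle\cong F_5\rtimes\Z\]
is not quasiisometric to any injective metric space.
\end{corollary}

\medskip

Our starting point is the argument by which Cashen, Chu, and Tao \cite[Appendix~B]{CCT}, building on \cite{Hae16,Hod23}, obstruct equivariant coarse medians. They pass to an asymptotic cone, differentiate at a generic point, and rescale. This makes the structure linear, and they can then read off that a finite group of symmetries is hyperoctahedral. We linearize an injective metric in the same way, obtaining a flat $F$ isometric to $\ell^n_\infty$. We have no symmetries, so the constraint must come from branching. The main new step, in Section~\ref{sec:flats}, shows that a natural projection to $F$ sends any Lipschitz hypersurface disjoint from $F$ to one whose tangent hyperplanes are hyperoctahedral mirrors. In Section~\ref{sec:obstruction} a degree argument transfers this conclusion to the branching hyperplanes. In Section~\ref{sec:models} we remove the extra $\R$ factor in type $A_n$, by retracting $X\times\R$ onto a tilted copy of $X$. We do not treat buildings of nonaffine Coxeter type.

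\section{Preliminaries}\label{sec:prelim}
We write $\ell_\infty^n$ for $\R^n$ with the maximum norm, $e_1,\dots,e_n$ for its standard basis, and $s_+:=\max\{s,0\}$. Asymptotic cones are taken with arbitrary basepoints and scaling sequences.

\subsection{Injective spaces}
Call a family of points $p_a$ of a metric space $Y$, with real radii $r_a$, \emph{admissible} if $r_a+r_b\geq d(p_a,p_b)$ for all $a,b$. Then $Y$ is \emph{injective} if for each admissible family there is $y\in Y$ with $d(y,p_a)\leq r_a$ for all $a$. This agrees with the definition in the introduction. We say $Y$ is \emph{countably injective} if the condition holds for countable families. It is \emph{coarsely injective} if the condition holds for all families with $r_a+C$ in place of $r_a$ in the conclusion, for a fixed $C$.

Injectivity passes to $1$--Lipschitz retracts and to finite products with the maximum metric. A coarsely injective space is coarsely dense in its injective hull \cite[Proposition~3.12]{CCGHO}, so it has an injective model. A countably injective space is complete, as one sees by giving the terms of a Cauchy sequence $(p_a)$ the radii $\lim_b d(p_a,p_b)$.

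\begin{lemma}[{cf.\ \cite{Hod23}}]\label{lem:cone}
Every asymptotic cone of an injective space is countably injective.
\end{lemma}
\begin{proof}
Let $d_i$ be the rescaled metrics, and let $p_a=[(p_{a,i})]$, with radii $r_a$, $a\geq1$, be admissible in the cone. Let $k(i)$ be the largest $k\leq i$ such that $d_i(p_{a,i},p_{b,i})\leq r_a+r_b+2/k$ for all $a,b\leq k$. Then $k(i)\to\infty$ along the ultrafilter. Choose $y_i$ with $d_i(y_i,p_{a,i})\leq r_a+1/k(i)$ for $a\leq k(i)$. The point $[(y_i)]$ is as required.
\end{proof}

The usual Lipschitz extension argument gives common points that depend on a parameter.

\begin{lemma}\label{lem:selection}
Let $Y$ be countably injective, let $(p_a)$ be a countable family in $Y$, and let $Z$ be a separable metric space. Suppose $r_a\from Z\to\R$ are $L$--Lipschitz functions such that $(p_a,r_a(z))$ is admissible for each $z$. Then there is an $L$--Lipschitz map $c\from Z\to Y$ with $d(c(z),p_a)\leq r_a(z)$ for all $a$ and $z$.
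\end{lemma}
\begin{proof}
Define $c$ inductively on a dense sequence $z_1,z_2,\dots$. At step $k$, take the points $p_a$ with radii $r_a(z_k)$, together with the points $c(z_j)$, $j<k$, with radii $Ld(z_j,z_k)$. This family is admissible, because $c$ is $L$--Lipschitz so far and $d(c(z_j),p_a)\leq r_a(z_j)\leq r_a(z_k)+Ld(z_j,z_k)$. Let $c(z_k)$ be a common point of the balls. Finally, extend $c$ to $Z$ by completeness.
\end{proof}

\subsection{Rank and differentiation}
The \emph{asymptotic rank} of a metric space is the supremum of those $k$ for which some asymptotic cone contains a biLipschitz copy of $[0,1]^k$. It is a quasiisometry invariant. We detect cubes using finite configurations that come from Dress's description of the cells of an injective hull \cite{Dre84}.

\begin{definition}\label{def:frame}
A \emph{$k$--frame} consists of points $p_{\pm1},\dots,p_{\pm k}$ for which there are positive radii $r_{\pm1},\dots,r_{\pm k}$ with $r_a+r_{-a}=d(p_a,p_{-a})$ for all $a$, and $r_a+r_b>d(p_a,p_b)$ whenever $b\neq-a$.
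\end{definition}

Being a $k$--frame depends only on the mutual distances of the points. It is preserved by rescaling these distances and by perturbing them slightly.

\begin{lemma}\label{lem:frame}
A countably injective space with a $k$--frame contains an isometric copy of a cube $[-\epsilon,\epsilon]^k\subset\ell_\infty^k$. Hence no asymptotic cone of an injective space of asymptotic rank at most $n$ contains an $(n+1)$--frame.
\end{lemma}
\begin{proof}
For small $\epsilon$ and $t\in[-\epsilon,\epsilon]^k$, the radii $r_{\pm j}\pm t_j$ are admissible. Lemma~\ref{lem:selection} gives a $1$--Lipschitz map $c$ on the cube with $d(c(t),p_{\pm j})\leq r_{\pm j}\pm t_j$. These two bounds sum to $d(p_j,p_{-j})$, so both are equalities. Thus $d(c(t),c(t'))\geq|t_j-t'_j|$ for each $j$, and $c$ is isometric. The second claim follows using Lemma~\ref{lem:cone}.
\end{proof}

\begin{theorem}[{Kirchheim \cite[Theorem~2]{Kir94}}]\label{thm:kirchheim}
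Let $c$ be a Lipschitz map from an open set $U\subset\R^N$ to a metric space. For almost every $x\in U$ there is a seminorm $\nu$ on $\R^N$ such that
\[d(c(x+v),c(x+w))=\nu(v-w)+o(|v|+|w|).\]
\end{theorem}
We call $\nu$ the \emph{metric differential} of $c$ at $x$.

\subsection{Branching}
\begin{definition}[{cf.\ \cite{MP}}]\label{def:branching}
A quasiisometric embedding $\phi\from\R^n\to X$ \emph{branches along} a linear hyperplane $H$ if there is $L\geq1$ with the following property. For every $p\in\R^n$ there is an $(L,L)$--coarsely Lipschitz map $\psi\from H\times[0,\infty)\to X$ such that for all $x\in H$ and $t\geq0$:
\[d(\psi(x,0),\phi(p+x))\leq L\qquad\text{and}\qquad d(\psi(x,t),\phi(\R^n))\geq t/L-L.\]
\end{definition}
This property is preserved by composing $\phi$ with a quasiisometric embedding.

\begin{lemma}\label{lem:standard}
A standard space $X$ of rank $n$ has asymptotic rank $n$, and each of its maximal flats branches along every hyperplane of the Weyl arrangement.
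\end{lemma}
\begin{proof}
The asymptotic cones of $X$ are Euclidean buildings of rank $n$ \cite[Section~5]{KL97}. Their compact subsets have topological dimension at most $n$, by \cite[Theorem~A]{Kle99}. This proves the first claim.

For the second we may work in one irreducible factor. Let $F$ be a maximal flat, $p\in F$, and $H$ a hyperplane of the arrangement. In a symmetric space, the parallel set of $p+H$ is a convex subspace $H\times M$, where $M$ is a rank one symmetric space of noncompact type, and $F=H\times\gamma$ for a geodesic $\gamma\subset M$. Take the product of $H$ with a ray orthogonal to $\gamma$ at the point corresponding to $p$. In a building, $F$ has a wall parallel to $H$ at uniformly bounded distance from $p$. By thickness this wall bounds a third half-apartment, whose union with $F$ is isometric to the product of $H$ with a tripod. In both cases we obtain an isometric embedding $\psi$ with $d(\psi(x,t),F)=t$.
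\end{proof}

\subsection{Hyperoctahedrality}
The \emph{mirrors} of $\ell_\infty^n$ are the $n^2$ hyperplanes $\{x_i=0\}$ and $\{x_i=\pm x_j\}$, $i\neq j$. They are the kernels of the roots of $B_n$. Thus a set of hyperplanes is hyperoctahedral if a linear isomorphism takes all of them to mirrors.

\begin{proposition}\label{prop:arrangements}
The Weyl arrangement of a standard space is hyperoctahedral if and only if there is no factor of type $E_6$, $E_7$, $E_8$, $F_4$, or $G_2$.
\end{proposition}
\begin{proof}
The arrangements of types $B_r$, $C_r$, and $D_r$ consist of mirrors. The arrangement $\{x_i=x_j\}$ of type $A_r$ consists of mirrors in the coordinates $x_i-x_{r+1}$, $1\leq i\leq r$. For a product, combine the coordinates of the factors.

Conversely, suppose the arrangement consists of mirrors, and let $V$ be the span of the roots of an irreducible factor of rank $r\geq2$. The roots of $B_n$ in $V$ form a parabolic subsystem of rank $r$. It has type $B_a\times A_{b_1}\times\dots\times A_{b_s}$, with $a+\sum b_i=r$. So it has $a^2+\sum b_i(b_i+1)/2\leq r^2$ root lines, with equality only if $a=r$. The systems $G_2$, $F_4$, $E_7$, and $E_8$ have $6$, $24$, $63$, and $120$ root lines, which exceeds $r^2$ in each case. The system $E_6$ has $36$, so its root lines would be exactly those of $B_6$. This is impossible: $B_6$ has four coplanar root lines, while a plane contains at most three root lines of $E_6$.
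\end{proof}

\section{Top rank flats in injective spaces}\label{sec:flats}
Throughout this section, $Y$ is a countably injective space with no $(n+1)$--frame.

\subsection{Differentials}
The first lemma says that a geodesic arriving at the center of an approximate $n$--dimensional cross can be prolonged, with small error, along one of its arms.

\begin{lemma}\label{lem:prolong}
Let $0<\delta<1/2$ and $r>0$. Suppose that the mutual distances of $y,p_{\pm1},\dots,p_{\pm n}\in Y$ are within $\delta r$ of those of $0,\pm re_1,\dots,\pm re_n\in\ell_\infty^n$. If $z\in Y$ and $d(z,y)>2\delta r$, then
\[\max_a d(z,p_a)\geq d(z,y)+(1-3\delta)r.\]
\end{lemma}
\begin{proof}
Suppose not. Give $p_a$ the radius $r_a:=d(p_a,p_{-a})/2\geq(1-\delta/2)r$. Give $y$ the radius $r_y:=2\delta r$, and give $z$ the radius $r_z:=d(z,y)-2\delta r$. For $b\neq\pm a$:
\begin{align*}
d(p_a,p_b)&\leq(1+\delta)r<(2-\delta)r\leq r_a+r_b,\\
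d(y,p_a)&\leq(1+\delta)r<(1+3\delta/2)r\leq r_y+r_a,\\
d(z,p_a)&<d(z,y)+(1-3\delta)r<r_z+r_a.
\end{align*}
So the pairs $(p_j,p_{-j})$ and $(y,z)$ form an $(n+1)$--frame, a contradiction.
\end{proof}

A \emph{horofunction} on $Y$ is a pointwise limit of functions $d(\cdot,q_k)-C_k$, where $C_k\in\R$ and the $q_k$ leave every bounded set. Horofunctions are $1$--Lipschitz.

\begin{proposition}\label{prop:differentials}
Let $U\subset\R^N$ be open, and suppose a Lipschitz map $c\from U\to Y$ has metric differential $\nu$ at $x$. Suppose $\ker\nu$ has codimension at least $n$. Then:
\begin{enumerate}
\item There are linearly independent functionals $\varepsilon_1,\dots,\varepsilon_n$ with $\nu=\max_j|\varepsilon_j|$.\label{item:norm}
\item If $h$ is a horofunction and $h\circ c$ is differentiable at $x$, then its differential is one of the $\pm\varepsilon_j$.\label{item:horo}
\end{enumerate}
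\end{proposition}
\begin{proof}
Regard $\nu$ as a norm on $E:=\R^N/\ker\nu$. It is differentiable at a dense set of unit vectors $v$. At such a $v$ there is a unique functional $\lambda_v\leq\nu$ with $\lambda_v(v)=1$. Suppose $v_0,\dots,v_n$ are such vectors whose functionals are distinct up to sign. If $\nu(v_i\pm v_j)=2$ with $i\neq j$, then a functional $\lambda\leq\nu$ with $\lambda(v_i\pm v_j)=2$ equals both $\lambda_{v_i}$ and $\pm\lambda_{v_j}$. Hence $\nu(v_i\pm v_j)<2$, so the points $\pm v_i$, with radii $1$, form an $(n+1)$--frame in $E$. After lifting the $v_i$ to $\R^N$, the points $c(x\pm rv_i)$ form an $(n+1)$--frame in $Y$ for small $r$, a contradiction.

So there are at most $n$ functionals $\lambda_v$, up to sign. By density, $\nu$ is the maximum of their absolute values. Since $\dim E\geq n$, there are exactly $n$ of them and they are independent. This proves \eqref{item:norm}.

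Let $\lambda$ be the differential of $h\circ c$. Since $h$ is $1$--Lipschitz, $|\lambda|\leq\nu$, so $\lambda=\sum a_j\varepsilon_j$ with $\sum|a_j|\leq1$. Choose vectors $w_j$ with $\varepsilon_j(w_j)=1$ and $\varepsilon_i(w_j)=0$ for $i\neq j$. Fix $0<\delta<1/2$. For all small $r$, the points $y:=c(x)$ and $p_{\pm j}:=c(x\pm rw_j)$ satisfy the hypothesis of Lemma~\ref{lem:prolong}. Apply that lemma with $z=q_k$, where $(q_k)$ defines $h$, and let $k\to\infty$. We get
\[\max_a h(p_a)\geq h(y)+(1-3\delta)r.\]
Letting $r\to0$ and then $\delta\to0$ gives $\max_j|a_j|\geq1$. Thus $\lambda=\pm\varepsilon_j$ for some $j$.
\end{proof}

\subsection{Coordinates from a flat}
Now suppose $F\subset Y$ is an isometric copy of $\ell_\infty^n$, and identify the two. For $z\in Y$ define:
\[u_j(z):=\lim_{R\to\infty}\big(d(z,-Re_j)-R\big),\qquad l_j(z):=\lim_{R\to\infty}\big(R-d(z,Re_j)\big).\]
The functions $u_j$ and $-l_j$ are horofunctions. The triangle inequality gives $l_j\leq u_j$, and on $F$ both equal the coordinate $x_j$. So each $z$ determines a box $\prod_j[l_j(z),u_j(z)]$ in $F$. Denote its center by $m(z)$ and its half-widths by $\rho_j(z)$:
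\[m_j:=\frac{u_j+l_j}{2},\qquad \rho_j:=\frac{u_j-l_j}{2},\qquad \rho:=\max_j\rho_j.\]
All of these functions are $1$--Lipschitz, and $m\from Y\to F$ is a retraction.

\begin{lemma}\label{lem:distance}
For all $z\in Y$ and $x\in F$:
\[d(z,x)=\max_j\big(|x_j-m_j(z)|+\rho_j(z)\big).\]
In particular, $\rho(z)=d(z,m(z))$ is positive when $z\notin F$.
\end{lemma}
\begin{proof}
The right side is the largest of the numbers $u_j(z)-x_j$ and $x_j-l_j(z)$. Each is at most $d(z,x)$, since $u_j$ and $l_j$ are $1$--Lipschitz.

For the reverse inequality we may assume $z\neq x$. Letting $\delta\to0$ in Lemma~\ref{lem:prolong} shows that for every $r>0$ one of the points $x\pm re_j$ is at distance at least $d(z,x)+r$ from $z$. Some choice of sign and index occurs for arbitrarily large $r$. Suppose it is $x-re_j$, the other sign being symmetric. For fixed $R$ and sufficiently large such $r$:
\[d(z,x)+r\leq d(z,-Re_j)+d(-Re_j,x-re_j)=d(z,-Re_j)+r-R-x_j.\]
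Cancel $r$ and let $R\to\infty$ to get $d(z,x)\leq u_j(z)-x_j$.
\end{proof}

Next we push a Lipschitz family of points toward $F$ so that their boxes shrink at unit speed.

\begin{lemma}\label{lem:collar}
Let $U\subset\R^N$ be open and let $z\from U\to Y$ be Lipschitz. There is a Lipschitz map $c\from U\times(0,\infty)\to Y$ such that for all $x$, $t$, and $j$:
\[m(c(x,t))=m(z(x))\qquad\text{and}\qquad\rho_j(c(x,t))=\big(\rho_j(z(x))-t\big)_+.\]
\end{lemma}
\begin{proof}
Choose countable dense subsets of $z(U)$ and of $F$. To points $q$ of the first and $p$ of the second, assign the radii:
\[s_q(x,t):=d(q,z(x))+t,\qquad r_p(x,t):=\max_j\Big(|p_j-m_j(z(x))|+\big(\rho_j(z(x))-t\big)_+\Big).\]
These functions are uniformly Lipschitz. We check admissibility. For two points $q,q'$, use the triangle inequality through $z(x)$. For two points $p,p'$, use the triangle inequality through $m(z(x))$. For a mixed pair, Lemma~\ref{lem:distance} gives $d(z(x),p)\leq r_p+t$, so $d(q,p)\leq s_q+r_p$.

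Let $c$ be given by Lemma~\ref{lem:selection}. By density, $d(c(x,t),z(x))\leq t$, and $d(c(x,t),p)\leq r_p(x,t)$ for all $p\in F$. Take $p=\pm Re_j$ and let $R\to\infty$. With $m_j$ and $\rho_j$ evaluated at $z(x)$, we obtain:
\[m_j-(\rho_j-t)_+\leq l_j(c(x,t))\leq u_j(c(x,t))\leq m_j+(\rho_j-t)_+.\]
It remains to see that the outer inequalities are equalities. If $\rho_j\leq t$, the two ends agree. If $\rho_j>t$, it follows from $d(c(x,t),z(x))\leq t$, since $l_j$ and $u_j$ are $1$--Lipschitz.
\end{proof}

\subsection{Projecting to the flat}
\begin{proposition}\label{prop:projection}
Let $U\subset\R^N$ be open, let $z\from U\to Y\smallsetminus F$ be Lipschitz, and let $g:=m\circ z$. For almost every $x\in U$, either the derivative $D_xg$ has rank at most $n-2$, or its image is a mirror.
\end{proposition}
\begin{proof}
Take $c$ from Lemma~\ref{lem:collar}. By Rademacher's theorem, Theorem~\ref{thm:kirchheim}, and Fubini's theorem, almost every $x$ has the following two properties. The functions $g_j$, $\rho_j\circ z$, and $\rho\circ z$ are differentiable at $x$, and $c$ has a metric differential at $(x,t)$ for almost every $t$. Fix such an $x$ at which $D_xg$ has rank at least $n-1$.

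Let $J:=\{j\mid\rho_j(z(x))=\rho(z(x))\}$, which is nonempty. For $j\in J$, the nonnegative function $(\rho-\rho_j)\circ z$ vanishes at $x$, so $d(\rho_j\circ z)=d(\rho\circ z)$ there. Since $\rho(z(x))>0$, we can choose $0<t<\rho(z(x))$ such that $t>\rho_j(z(x))$ for all $j\notin J$, and such that $c$ has a metric differential $\nu$ at $(x,t)$.

Set $\tau:=d(\rho\circ z)-dt$, a functional on $\R^N\times\R$. By Lemma~\ref{lem:collar}, at $(x,t)$ we have:
\begin{equation}\label{eq:functionals}
\begin{aligned}
d(u_j\circ c)&=dg_j+\tau\quad\text{and}\quad d(l_j\circ c)=dg_j-\tau&&\text{for }j\in J,\\
d(u_j\circ c)&=dg_j&&\text{for }j\notin J.
\end{aligned}
\end{equation}
The span of these functionals contains $\tau$ and all of the $dg_j$. It has dimension at least $n$, because $\tau$ involves $dt$ and the $dg_j$ do not. The functionals all vanish on $\ker\nu$, so $\ker\nu$ has codimension at least $n$. By Proposition~\ref{prop:differentials}, they take at most $n$ values up to sign. But \eqref{eq:functionals} has $n+|J|>n$ entries, so two of them agree up to sign.

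Compare the $dt$ coefficients of these two entries. If they vanish, then $dg_i=\pm dg_j$ for distinct $i,j\notin J$. Otherwise $dg_i+\sigma\tau=\eta(dg_j+\sigma'\tau)$ for signs $\sigma,\sigma',\eta$, where $(i,\sigma)\neq(j,\sigma')$. Then $\sigma=\eta\sigma'$ and $dg_i=\eta\,dg_j$. If $i=j$ this forces $\eta=-1$, so $dg_j=0$. In every case the image of $D_xg$ lies in a mirror, and it equals that mirror by the assumption on rank.
\end{proof}

\section{Obstructing injective models}\label{sec:obstruction}
We first prove an exact version of Theorem~\ref{thm:obstruction}. Miesch \cite{Mie15} observed a related dependence on slope when gluing half-planes of $\ell^2_\infty$. Here we assume nothing about the metric on the attached piece beyond a Lipschitz bound.

\begin{theorem}\label{thm:branching}
Let $n\geq2$, let $Y$ be countably injective with no $(n+1)$--frame, and let $F=\ell_\infty^n$ be isometrically embedded in $Y$. Let $H\subset F$ be a linear hyperplane. Suppose there is a Lipschitz map $\psi\from H\times[0,1]\to Y$ such that $\psi(x,0)=x$ and $\psi(x,t)\notin F$ for all $x\in H$ and $t>0$. Then $H$ is a mirror.
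\end{theorem}
\begin{proof}
Let $G:=m\circ\psi\from H\times[0,1]\to F$, and let $g:=G(\cdot,1)$. The distance from $G(x,t)$ to $x$ is uniformly bounded, so $G$ is proper and $g(H)$ is closed. By Proposition~\ref{prop:projection}, applied on $H\times(0,1)$, the Jacobian of $G$ vanishes almost everywhere. By the area formula, the image of $G$ has measure zero in $F$.

We claim $H\subset g(H)$. If not, some open ball centered on $H$ is disjoint from $g(H)$. Choose two points of this ball that lie on opposite sides of $H$ and outside the image of $G$, and let $I$ be the straight segment between them. The homotopy $G$ is proper and avoids the endpoints of $I$, so the mod $2$ intersection number of $G(\cdot,t)$ with $I$ is independent of $t$. It is $1$ for $t=0$ and $0$ for $t=1$. This contradiction proves the claim.

Let $E:=g^{-1}(H)$. Since $g(E)=H$, the area formula shows that $Dg$ has rank $n-1$ on a subset of $E$ of positive $(n-1)$--dimensional measure. Let $\lambda$ be a functional with kernel $H$. The Lipschitz function $\lambda\circ g$ vanishes on $E$, so its derivative vanishes almost everywhere on $E$. Hence the image of $Dg$ equals $H$ on a set of positive measure. Proposition~\ref{prop:projection}, applied to $\psi(\cdot,1)$, now says that $H$ is a mirror.
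\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
The case $n=1$ is trivial, so let $n\geq2$. After composing with the given embedding, we may assume that $X$ is injective, of asymptotic rank at most $n$.

First we linearize the metric along $\phi$. By a diagonal argument, there is a sequence of numbers $R\to\infty$ along which $d(\phi(Rv),\phi(Rw))/R$ converges for all rational $v,w\in\R^n$. Since $\phi$ is a quasiisometric embedding, it converges for all $v,w$, and the limit is a metric $d'$ that is biLipschitz to the Euclidean one. Apply Theorem~\ref{thm:kirchheim} to the identity map $\R^n\to(\R^n,d')$. We get a point $p$ and a norm $\nu$ such that $d'(p+sv,p+sw)/s\to\nu(v-w)$ as $s\to0$.

Set $s_i:=1/i$, and choose terms $R_i$ of the above sequence. If these grow quickly enough, then $r_i:=s_iR_i\to\infty$ and, with $p_i:=R_ip$,
\begin{equation}\label{eq:limit}
\frac{d\big(\phi(p_i+r_iv),\phi(p_i+r_iw)\big)}{r_i}\longrightarrow\nu(v-w)
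\end{equation}
for all rational $v,w$, and hence for all $v,w$.

Let $Y$ be an asymptotic cone of $X$ with basepoints $\phi(p_i)$ and scales $r_i$. By Lemmas~\ref{lem:cone} and~\ref{lem:frame}, it is countably injective and has no $(n+1)$--frame. By \eqref{eq:limit}, the map $v\mapsto[(\phi(p_i+r_iv))]$ identifies $(\R^n,\nu)$ isometrically with a subspace $F\subset Y$. By Proposition~\ref{prop:differentials}\eqref{item:norm}, there are linear coordinates in which $\nu$ is the maximum norm.

Suppose $\phi$ branches along $H$, and let $\psi_i$ be the map of Definition~\ref{def:branching} for the point $p_i$. Then $\psi(x,t):=[(\psi_i(r_ix,r_it))]$ is $L$--Lipschitz, with $\psi(x,0)=x$ and $d(\psi(x,t),F)\geq t/L$. By Theorem~\ref{thm:branching}, $H$ is a mirror. The coordinates were chosen independently of $H$, so the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:free_by_cyclic}]
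The group $\Gamma$ is the mapping torus of the automorphism $a\mapsto a$, $s_i\mapsto a^{-i}s_ia^i$ of $F_5$. Take a flat torus $T$ with fundamental group $\langle a,t\rangle$. For each $i$, glue another flat torus to $T$ isometrically along a simple closed geodesic representing $a^it$. The resulting compact $2$--complex is nonpositively curved \cite[Chapter~II.11]{BH99} and has fundamental group $\Gamma$. Its universal cover $X$ is a proper cocompact CAT(0) space with no $3$--flat, so it has asymptotic rank $2$, by \cite[Theorem~C]{Kle99}.

A plane of $X$ covering $T$ branches along the four lines spanned by $(i,1)$, $0\leq i\leq3$. These have cross ratio $4/3$. The four mirrors of $\ell_\infty^2$, in any order, have cross ratio $-1$, $2$, or $1/2$. So the four lines are not hyperoctahedral. An injective model for $X$ would have asymptotic rank $2$, contradicting Theorem~\ref{thm:obstruction}.
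\end{proof}

\section{Constructing injective models}\label{sec:models}
If $\Delta$ is a building of type $\widetilde A_n$, the \emph{extended building} is $\Delta\times\R$. Its apartments are copies of $\R^{n+1}$, in which the $\R$ factor is spanned by $(1,\dots,1)$ and the Weyl group permutes the coordinates.

\begin{theorem}[{Haettel \cite{Hae24}; see also \cite{CCHO,Hir20}}]\label{thm:haettel}
The natural piecewise $\ell^\infty$ length metric is injective on every Euclidean building of type $\widetilde B_n$, $\widetilde C_n$, or $\widetilde D_n$, and on every extended building of type $\widetilde A_n$.
\end{theorem}

These metrics are biLipschitz to the CAT(0) metrics. The corresponding statement for symmetric spaces is Proposition~\ref{prop:finsler}. It remains to remove the $\R$ factor in type $A_n$. We do so by retracting onto the graph of a function built from Busemann functions.

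\begin{proposition}\label{prop:typeA_building}
Every building $\Delta$ of type $\widetilde A_n$ is biLipschitz to an injective metric space.
\end{proposition}
\begin{proof}
Let $Y:=\Delta\times\R$, with the metric of Theorem~\ref{thm:haettel}. Identify one apartment with $\R^{n+1}$, and consider the chamber at infinity of $\Delta$ determined by the cone $C:=\{x_1\geq\dots\geq x_{n+1}\}$. Call an apartment \emph{adapted} if it has this chamber at infinity. Every chamber of $\Delta$ lies in an adapted apartment. The retraction centered at this chamber at infinity gives functions $x_1,\dots,x_{n+1}$ on $Y$ that restrict to standard coordinates on each adapted apartment.

For $y\in Y$ and $v\in C$, the point $y+v$ is the same in all adapted apartments containing $y$, because there is a unique CAT(0) ray from $y$ to a given point at infinity. Both $e_1$ and $-e_{n+1}$ belong to $C$. So, with $\beta:=x_1+x_{n+1}$, we may define:
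\[\pi(y):=y+(-\beta(y))_+\,e_1-(\beta(y))_+\,e_{n+1}.\]
This map preserves each adapted apartment, where it is given by:
\[(x_1,\dots,x_{n+1})\mapsto\big(\max\{x_1,-x_{n+1}\},\,x_2,\dots,x_n,\,\min\{x_{n+1},-x_1\}\big).\]
This formula is $1$--Lipschitz for the maximum norm. Thus $\pi$ does not increase the length of piecewise linear paths, so it is $1$--Lipschitz on $Y$. It is a retraction onto $Z:=\{\beta=0\}$, and hence $Z$ is injective.

Finally, $\beta$ is Lipschitz, and translation by $s(1,\dots,1)$ adds $2s$ to it. So $Z\subset\Delta\times\R$ is the graph of a Lipschitz function on $\Delta$, and is therefore biLipschitz to $\Delta$.
\end{proof}

For symmetric spaces we use a smooth analogue of $\pi$, in which sums replace maxima.

\begin{proposition}\label{prop:typeA_symmetric}
Every irreducible symmetric space $M$ of noncompact type and of type $A_n$, $n\geq2$, is biLipschitz to a coarsely injective metric space.
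\end{proposition}
\begin{proof}
By the classification of symmetric spaces, $M\times\R$ is the cone $\Omega$ of positive definite elements in the Jordan algebra of Hermitian $(n+1)\times(n+1)$ matrices over $\R$, $\mathbb{C}$, $\mathbb{H}$, or, for $n=2$, the octonions. The $\R$ factor acts by scaling. We use the basic theory of such cones \cite[Chapters~III--V]{FK94}. Write $x\leq y$ if $y-x\in\overline\Omega$; inversion reverses this order on $\Omega$. Consider the Thompson metric:
\[d(x,y):=\min\{\log\lambda\mid\lambda^{-1}x\leq y\leq\lambda x\}.\]
It is invariant under automorphisms of $\Omega$. On diagonal matrices it is the $\ell^\infty$ distance between the logarithms of the entries. So it is the metric of Proposition~\ref{prop:finsler}, and $(\Omega,d)$ is coarsely injective, say with constant $C$.

If $p$ is a primitive idempotent and $x\in\Omega$, then:
\[\det(x+tp)=\det(x)\big(1+t\tr(px^{-1})\big).\]
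Indeed, an automorphism of $\Omega$ taking $x$ to the identity takes $p$ to a multiple of a primitive idempotent, so the left side is affine in $t$. Its logarithmic derivative at $t=0$ is $\tr(px^{-1})$. The formula has two consequences:
\begin{equation}\label{eq:jordan}
\tr\big(p(x+tp)^{-1}\big)=\frac{\tr(px^{-1})}{1+t\tr(px^{-1})}\quad\text{for }t\geq0,\qquad\text{and}\qquad\frac{p}{\tr(px^{-1})}\leq x.
\end{equation}
The first is obtained by logarithmic differentiation. The second holds because $x-tp$ remains invertible, and so remains in $\Omega$, for $0\leq t<1/\tr(px^{-1})$.

Let $p$ and $q$ be the first and last diagonal matrix units. Define positive functions $a(x):=\tr(px^{-1})$ and $b(x):=\tr(qx)$, and let $Z:=\{a=b\}$. For $x\in\Omega$ set:
\[y:=x+\frac{p}{b(x)},\qquad\pi(x):=\left(y^{-1}+\frac{q}{a(x)}\right)^{-1}.\]
We check three properties of $\pi$, writing $a=a(x)$ and $b=b(x)$.

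First, $\pi(x)\in Z$. Since $\tr(pq)=0$, we have $b(y)=b$ and $a(\pi(x))=a(y)$. Apply the identity in \eqref{eq:jordan} to $(x,p)$ and to $(y^{-1},q)$. It gives $a(y)=ab/(a+b)=b(\pi(x))$.

Second, $\pi$ is $1$--Lipschitz. If $\lambda^{-1}x\leq x'\leq\lambda x$, then $a(x')/a$ and $b(x')/b$ lie in $[\lambda^{-1},\lambda]$. Sums and inverses preserve such two-sided bounds, so $\lambda^{-1}\pi(x)\leq\pi(x')\leq\lambda\pi(x)$.

Third, $\pi$ moves points of $Z$ by at most $\log2$. If $a=b$, then the inequality in \eqref{eq:jordan} gives $x\leq y\leq2x$ and $y^{-1}\leq\pi(x)^{-1}\leq2y^{-1}$. Hence $x/2\leq\pi(x)\leq2x$.

Given an admissible family $(z_i,r_i)$ in $Z$, choose $w\in\Omega$ with $d(w,z_i)\leq r_i+C$. Then $\pi(w)\in Z$ and $d(\pi(w),z_i)\leq r_i+C+\log2$. So $Z$ is coarsely injective. Finally, $\log b-\log a$ is Lipschitz, and scaling by $e^s$ adds $2s$ to it. Thus $Z$ is the graph of a Lipschitz function on $M$, and is biLipschitz to $M$.
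\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
By Lemma~\ref{lem:standard}, an injective model for $X$ has asymptotic rank $n$, so \eqref{item:model} implies \eqref{item:embed}. The same lemma and Theorem~\ref{thm:obstruction} show that \eqref{item:embed} implies \eqref{item:arrangement}. Conditions \eqref{item:arrangement} and \eqref{item:type} are equivalent by Proposition~\ref{prop:arrangements}.

Assume \eqref{item:type}. It suffices to find an injective model for each factor. Lines and simplicial trees are injective. The other building factors are covered by Theorem~\ref{thm:haettel} and Proposition~\ref{prop:typeA_building}. Symmetric factors of rank one, and those whose Weyl group has type $B_r=C_r$ or $D_r$, are covered by Proposition~\ref{prop:finsler}. The remaining symmetric factors have type $A_r$, and are covered by Proposition~\ref{prop:typeA_symmetric}.
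\end{proof}

Corollary~\ref{cor:lattices} follows because a uniform lattice is quasiisometric to the associated symmetric space or Bruhat--Tits building. Corollary~\ref{cor:JL} follows from the equivalence of \eqref{item:model}, \eqref{item:embed}, and \eqref{item:type}, together with the characterization from \cite{JL} quoted in the introduction.

\appendix
\section{Invariant \texorpdfstring{$\ell^\infty$}{l-infinity} metrics on symmetric spaces}\label{sec:finsler}
For classical groups the following is due to Haettel \cite{Hae22}, who works with spaces of norms. We also need the real forms of exceptional groups whose restricted root systems are classical, so we give a uniform proof.

Let $X$ be a symmetric space of noncompact type, or the product of one with $\R$. Let $G$ be the identity component of its isometry group, and identify a maximal flat isometrically with $\R^n$. Assume that the Weyl group $W$ permutes $\{\pm e_1,\dots,\pm e_n\}$. Every pair $(x,y)$ in $X$ is a $G$--translate of a pair $(0,v)$ in $\R^n$, with $v$ unique up to $W$. Define $d_\infty(x,y):=\|v\|_\infty$.

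\begin{proposition}\label{prop:finsler}
The function $d_\infty$ is a coarsely injective metric on $X$, biLipschitz to the Riemannian metric.
\end{proposition}
\begin{proof}
Let $\Theta\subset\partial X$ be the union of the $G$--orbits of the directions $\pm e_j$. It is compact, and it meets the boundary of $\R^n$ in exactly these $2n$ directions. Let $b_\xi$ be the Busemann function of $\xi\in\Theta$, normalized at $0$. Kostant's convexity theorem \cite{Kos73} says that the Iwasawa projections of the translates of $v$ by the stabilizer of $0$ fill the convex hull of $Wv$. Busemann functions are linear functions of Iwasawa projections, so:
\begin{equation}\label{eq:kostant}
d_\infty(x,y)=\max_{\xi\in\Theta}\big(b_\xi(x)-b_\xi(y)\big).
\end{equation}
This gives the triangle inequality. Symmetry and the biLipschitz claim are clear from the definition.

Let $D:=\dim X+1$. We claim there is $R$ such that for all $p\in X$ and $\xi,\eta\in\Theta$:
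\begin{equation}\label{eq:opposite}
\cos\angle_p(\xi,\eta)\leq-1/D\implies(b_\xi+b_\eta)(p)\leq\inf_X(b_\xi+b_\eta)+2R.
\end{equation}
By homogeneity we may fix $p$. The pairs $(\xi,\eta)$ satisfying the hypothesis form a compact set $P$. Any such pair lies in the boundary of a maximal flat, so its Tits angle is $0$, $\pi/2$, or $\pi$. The Tits angle is at least $\angle_p(\xi,\eta)>\pi/2$, so $\xi$ and $\eta$ are the ends of a geodesic line. By the Bruhat decomposition, the $G$--orbit of a pair of opposite points is open in $\Theta^2$. Hence every pair in $P$ has a neighborhood consisting of its translates by a compact subset of $G$. By compactness, there is $R$ such that every pair in $P$ is joined by a line passing within Riemannian distance $R$ of $p$. The function $b_\xi+b_\eta$ is convex and $2$--Lipschitz, and its gradient vanishes on that line. This proves \eqref{eq:opposite}.

Let $(x_i,r_i)$ be an admissible family for $d_\infty$. We show that the balls of radii $r_i+R$ have a common point. Balls are compact, so we may assume that the family is finite. Let $p$ minimize the proper function:
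\[f(p):=\max_i\big(d_\infty(p,x_i)-r_i\big)=\max_{i,\,\xi\in\Theta}\big(b_\xi(p)-b_\xi(x_i)-r_i\big).\]
Consider the unit vectors $\nabla b_\xi(p)$ for the pairs $(i,\xi)$ that attain this maximum. Their convex hull contains $0$; otherwise, by compactness of $\Theta$, some direction at $p$ would decrease $f$. By Carath\'eodory's theorem, $0=\sum\lambda_av_a$ is a convex combination of at most $D$ of them. Expanding $|\sum\lambda_av_a|^2=0$ and using $\sum\lambda_a^2\geq1/D$, we find two whose inner product is at most $-1/D$. Say they come from $(i,\xi)$ and $(j,\eta)$.

By admissibility and \eqref{eq:kostant}, $b_\xi(x_j)\leq b_\xi(x_i)+r_i+r_j$. Combining this with \eqref{eq:opposite}:
\begin{align*}
2f(p)&=(b_\xi+b_\eta)(p)-b_\xi(x_i)-b_\eta(x_j)-r_i-r_j\\
&\leq(b_\xi+b_\eta)(p)-(b_\xi+b_\eta)(x_j)\leq2R.
\end{align*}
Thus $d_\infty(p,x_i)\leq r_i+R$ for all $i$.
\end{proof}

\end{document}
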